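\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Mcal}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}

\begin{document}
\title{\bfseries Finite total curvature of anisotropic minimal annuli via an estimate for the lowest sheet}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
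We prove that, for every elliptic parametric integrand on $\R^3$, a properly embedded stationary annulus lying above a sufficiently shallow cone has finite total curvature. For the area integrand this is a theorem of Colding and Minicozzi. We deduce it from a one-sided curvature estimate for the lowest sheet of a locally simply connected embedded surface, which requires no bound on area or index. We also prove that, in arbitrary topology, the lowest sheet is a graph with small holes. The main obstacle is that neither a monotonicity formula nor a curvature estimate for stable surfaces is at hand for a general integrand.
\end{abstract}

\section{Introduction}

Surface energies that depend on the normal direction model crystalline interfaces and area in normed spaces, and their critical points are the subject of much current work. An \emph{elliptic integrand} is a smooth, positively one-homogeneous function $F:\R^3\setminus\{0\}\to(0,\infty)$ such that $D^2F(\nu)$ is positive definite on $\nu^\perp$ for all $\nu\neq0$. A surface $\Sigma$ with unit normal $N$ is \emph{$F$-minimal} if it is critical for
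\[
\Fcal(\Sigma)=\int_\Sigma F(N).
\]
The choice $F(\nu)=|\nu|$ gives the classical minimal surfaces. We assume no symmetry of $F$, not even $F(-\nu)=F(\nu)$.

In \cite{Col}, Collin proved the generalized Nitsche conjecture of Meeks and Rosenberg \cite{MR}: a properly embedded minimal annular end which is foliated by Jordan curves in the horizontal planes of a half-space has finite total curvature. Colding and Minicozzi \cite{CM1} showed that it is enough for the end to lie above a sufficiently shallow downward cone. Their proof rests on the one-sided curvature estimate \cite{CM3}, and through it on their theory of multivalued graphs and on curvature estimates for stable surfaces.

Much less is known for a general integrand. There are curvature estimates for graphs \cite{Jen}, curvature estimates and compactness theorems for embedded surfaces of controlled area and topology \cite{SS,Whi}, and half-space theorems for surfaces without boundary \cite{Ber,Yan}. But the monotonicity formula is lost \cite{All}. Estimates for stable surfaces without an area bound have been obtained under pinching conditions on $F$ \cite{Lin,CM2}; see \cite{JS} for recent progress. To our knowledge, it has remained open whether the cone theorem of \cite{CM1} holds for every elliptic integrand. In this article we show that it does.

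To prove this, we touch the surface from below with cones. Their vertices describe the graph of a Lipschitz supersolution. A gradient estimate along curves shows that this graph leaves the surface only over sets of small diameter. When small curves bound disks, we fill these holes inside the surface, and the first variation bounds the total area of the fillings. We then find a curve on the surface which projects onto a circle. Counting tangencies with vertical planes shows that it bounds a graph. Stable surfaces and multivalued graphs play no role, so the argument is also a different proof for the area integrand.

We write points of $\R^3$ as $(x,z)$ with $x\in\R^2$. An \emph{annular end} is a surface diffeomorphic to $\mathbb S^1\times[0,\infty)$. Our main result is the following.

\begin{thm}\label{thm:cone}
For every elliptic integrand $F$ there is $\delta_0>0$ with the following property. Let $E$ be a properly embedded $F$-minimal annular end which, outside a compact set, is contained in $\{z\ge-\delta_0|x|\}$. Then
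\begin{description}
\item{a)} outside a compact set, $E$ is the graph of a function over the exterior of a disk, and the gradient of this function has a limit at infinity;
\item{b)} $E$ has finite total curvature and quadratic area growth.
\end{description}
\end{thm}

The end of the helicoid shows that some confinement is necessary. For surfaces with several ends we obtain:

\begin{cor}\label{cor:top}
Let $M$ be a properly embedded $F$-minimal surface of finite topology with compact, possibly empty, boundary. Suppose that some plane meets $M$ in a compact set, or that one end of $M$ is a graph of sublinear growth over the exterior of a disk in some plane. Then all the ends of $M$ are graphs and $M$ has finite total curvature.
\end{cor}

Theorem \ref{thm:cone} follows from a local statement.

\begin{deff}
Let $\Omega\subset\R^2$ be a connected open set and $\Ccal=\Omega\times(-1,1)$. An \emph{$F$-minimal boundary} in $\Ccal$ is an $F$-minimal surface $\Sigma$, not necessarily connected, which is the relative boundary of a smooth open set $W\subset\Ccal$, oriented by the outer normal. Its \emph{lowest height} is the function $w(x)=\inf\{z:(x,z)\in\Sigma\}$.
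\end{deff}

If $\Omega$ is simply connected, every connected $F$-minimal surface properly embedded in $\Ccal$ is such a boundary.

\begin{thm}\label{thm:local}
Let $Y\subset\Omega$ be compact and $0<\delta\le1/4$. There are $\eps_0>0$ and $C$, depending only on $F,\Omega,Y,\delta$, with the following property. Let $\Sigma\subset\{z>0\}$ be an $F$-minimal boundary in $\Ccal$ which meets $Y\times(0,\eps]$, where $\eps\le\eps_0$.
\begin{description}
\item{a)} There are finitely many disjoint smooth closed topological disks $\Theta_j\subset\Omega$, of diameter less than $\delta$, such that $w$ is finite and smooth, with $|Dw|\le\delta$, near $Y\setminus\bigcup_j\Int\Theta_j$.
\item{b)} Suppose also that every simple closed curve of $\Sigma$ lying in a ball $B\subset\Ccal$ of radius at most $\delta$ bounds a disk in $\Sigma$. Then $w$ is smooth near $Y$, and
\[
w+|Dw|+|D^2w|\le C\eps\quad\text{on }Y.
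\]
\end{description}
\end{thm}

Small catenoids show that the holes in a) do occur. Two planes crossing at a small angle show that embeddedness is needed. Part b) controls only the lowest sheet, whereas the estimate of \cite{CM3} for the area integrand controls every sheet close to the plane. We do not prove that stronger estimate for general $F$, and Theorem \ref{thm:cone} does not need it.

The paper is arranged as follows. Section 2 gives the maximum principles we use and states the gradient estimate along curves. Section 3 proves Theorem \ref{thm:local} a), and Section 4 proves b). Section 5 treats annular ends. The gradient estimate is proved in Section 6, which is independent of Sections 3 to 5.

\section{Anisotropic minimal surfaces and supersolutions}

Planar disks are denoted by $D_r(x)$, with $D_r=D_r(0)$, and balls of $\R^3$ by $B(p,r)$.

\subsection{The maximum principle}

Let $\Sigma$ be $F$-minimal, with second fundamental form $\II$ and Gauss curvature $K$. Let $\mathsf a$ be the restriction of $D^2F(N)$ to $T\Sigma$. Its eigenvalues lie in $[\Lambda^{-1},\Lambda]$ for some $\Lambda=\Lambda(F)\ge1$. The Euler--Lagrange equation is $\tr(\mathsf a\,\II)=0$. It gives
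\begin{equation}\label{eq:qc}
|\II|^2\le-2\Lambda^2K,
\end{equation}
and, for a smooth function $\psi$ on $\R^3$,
\begin{equation}\label{eq:L}
\Lcal\psi:=\tr(\mathsf a\,\nabla_\Sigma^2\psi)=\tr\big(\mathsf a\,D^2\psi|_{T\Sigma}\big).
\end{equation}
Affine functions solve $\Lcal\psi=0$. Hence a compact $F$-minimal surface lies in the convex hull of its boundary. The next lemma uses Hildebrandt's quadratic barrier \cite{Hil}.

\begin{lem}\label{lem:balls}
There is $\kappa=\kappa(\Lambda)\in(0,1/4)$ with the following property. Let $S$ be a compact connected $F$-minimal surface with $\partial S\subset B(p,\kappa d)\cup B(q,\kappa d)$, where $d=|p-q|>0$. Then $S$ meets only one of these balls.
\end{lem}

\begin{proof}
Let $s$ be the coordinate along the line $pq$, measured from the midpoint, and let $\rho$ be the distance to this line. Put $\psi=2\Lambda^2\rho^2-s^2$. Each tangent plane contains a direction orthogonal to the line, so \eqref{eq:L} gives $\Lcal\psi\ge4\Lambda-2\Lambda>0$. For small $\kappa$, the function $\psi$ is negative on both balls, hence on $S$. Thus $S$ misses the plane $s=0$.
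\end{proof}

\subsection{Supersolutions in the plane}

An upward oriented graph is $F$-minimal when its height $u$ is critical for $\int F(-Du,1)$. We fix a smooth function $f$ on $\R^2$, equal to $F(-p,1)$ for $|p|\le1$, such that, after enlarging $\Lambda$,
\begin{equation}\label{eq:f}
\Lambda^{-1}I\le D^2f\le\Lambda I.
\end{equation}
(Cut off $F(-p,1)$ between $|p|=3$ and $|p|=4$. Then add a large multiple of a smooth convex function which vanishes for $|p|\le1$ and has bounded, uniformly positive Hessian for $|p|\ge2$.)

Put $A=Df$. A locally Lipschitz function $u$ is a \emph{supersolution} if the distribution
\[
\mu=-\Div A(Du)
\]
is a nonnegative measure. The difference $A(p)-A(q)$ is the image of $p-q$ under a symmetric matrix with eigenvalues in $[\Lambda^{-1},\Lambda]$. So the linear theory of \cite[Chapter 8]{GT} applies to supersolutions and to their differences, and the comparison principle holds. Testing with a cutoff function gives
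\begin{equation}\label{eq:mass}
\mu(D_r)\le\frac Cr\int_{D_{2r}}|Du|.
\end{equation}
If $u\ge0$ in $D_{4r}$, then
\begin{equation}\label{eq:harnack}
\frac1{r^2}\int_{D_r}u+\frac1r\int_{D_r}|Du|\le C\inf_{D_r}u.
\end{equation}
Indeed, the weak Harnack inequality \cite[Theorem 8.18]{GT} gives $\|u\|_{L^2(D_r)}\le Cr\inf_{D_r}u$, and the logarithmic Caccioppoli inequality gives $\|D\log u\|_{L^2(D_r)}\le C$. This argument applies to nonnegative supersolutions of any uniformly elliptic equation $\Div(\mathbf a(x)Du)=0$.

The main analytic tool is the following.

\begin{prop}\label{prop:curve}
Let $f$ satisfy \eqref{eq:f} and put $R=100$. Let $u$ be a supersolution in $D_{R\ell}(x)$, and let $\gamma$ be a continuous path in $\overline D_\ell(x)$ from $x$ to $\partial D_\ell(x)$. If $|Du|\ge L$ almost everywhere in some neighborhood of $\gamma$, then
\[
L\le\frac{C_*}{\ell^2}\int_{D_{R\ell}(x)}|Du|,\qquad C_*=C_*(\Lambda).
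\]
\end{prop}

The constant depends neither on the path nor on the size of the neighborhood. For the Laplacian, this can be deduced from Tolsa's weak-type estimate for the Cauchy transform in terms of analytic capacity \cite{Tol1,Tol2}. We assume the proposition for now and prove it in Section 6.

\section{The lowest sheet in arbitrary topology}

Let $\Sigma=\partial W$ be as in Theorem \ref{thm:local}. The connected set $\Omega\times(-1,0]$ misses $\Sigma$. We may assume that it lies in $W$: otherwise we exchange the two sides and replace $F(\nu)$ by $F(-\nu)$. In Sections 3 and 4, constants are independent of $\Sigma$ and $\eps$.

\subsection{The envelope of cones}

Fix a connected open set $\Omega_0$ with $Y\subset\Omega_0\Subset\Omega$. Fix $c\in(0,1)$ with $c<\frac\delta2\dist(\Omega_0,\R^2\setminus\Omega)$. For $L\in\{\delta/2,\delta\}$ and $x\in\Omega_0$, define
\[
u_L(x)=\min\Big\{c,\ \inf_{(y,z)\in\Sigma}\big(z+L|x-y|\big)\Big\}.
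\]
This function is $L$-Lipschitz, and $0\le u_{\delta/2}\le u_\delta\le w$. Where $u_L<c$ the infimum is attained, because the relevant points lie in a compact subset of $\Ccal$.

\begin{lem}\label{lem:super}
The function $u_L$ is a supersolution in $\Omega_0$.
\end{lem}

\begin{proof}
Let a smooth function $\varphi$ touch $u_L$ from below at $x_0$. We first show that
\begin{equation}\label{eq:visc}
\tr\big(D^2f(D\varphi)\,D^2\varphi\big)\le0\quad\text{at }x_0.
\end{equation}
If $u_L(x_0)=c$, then $\varphi$ has a local maximum and this is clear. Otherwise let $p=(y_0,z_0)$ attain the infimum. For $(y,z)\in\Sigma$ near $p$,
\[
z+L|x_0-y_0|\ge u_L(y+x_0-y_0)\ge\varphi(y+x_0-y_0),
\]
with equality at $p$. Hence, near $p$, $\Sigma$ is the graph of a function $g$ with $Dg(y_0)=D\varphi(x_0)$ and $D^2g(y_0)\ge D^2\varphi(x_0)$. No point of $\Sigma$ lies vertically below $p$. So the vertical segment below $p$ lies in $W$, and $N(p)$ points upward. Since $|Dg(y_0)|\le L<1$, the equation for $g$ gives \eqref{eq:visc}.

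To pass to distributions, let $u^\sigma(x)=\inf_y\big(u_L(y)+|x-y|^2/2\sigma\big)$. On a given compact subset and for small $\sigma$, this function is $L$-Lipschitz and semiconcave, and it inherits \eqref{eq:visc} by translation invariance. By Alexandrov's theorem,
\[
\tr\big(D^2f(Du^\sigma)D^2u^\sigma\big)\le0\quad\text{almost everywhere.}
\]
If $v_k$ are mollifications of $u^\sigma$, the functions $\Div A(Dv_k)$ are uniformly bounded above and converge almost everywhere to this expression. By Fatou's lemma, $u^\sigma$ is a supersolution. As $\sigma\to0$, we have $Du^\sigma\to Du_L$ almost everywhere along a sequence, and the lemma follows.
\end{proof}

We have $\inf_Yu_L\le\eps$. Applying \eqref{eq:harnack} along chains of disks, we obtain for each compact $Y'\subset\Omega_0$
\begin{equation}\label{eq:small}
\int_{Y'}\big(u_L+|Du_L|\big)\le C\eps,\qquad \sup_{Y'}u_L\le C\eps^{1/3}.
\end{equation}
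The second bound follows from the Lipschitz bound and from the first one on a larger compact set. In particular $u_L<c$ on $Y'$ when $\eps$ is small.

\subsection{The holes of the lowest sheet}

From now on we write $u=u_\delta$. Let $O$ be the open set of points near which $u$ is smooth and has its graph contained in $\Sigma$. On $O$ we have $u=w$, and the graph is upward oriented. Consider also the open set
\[
U=\{x\in\Omega_0:\ (x,u_{\delta/2}(x))\notin\Sigma\}.
\]

\begin{lem}\label{lem:contact}
Suppose $u(x_0)<c$. If $x_0\in U$ and $u_{\delta/2}$ is differentiable at $x_0$, then $|Du_{\delta/2}(x_0)|=\delta/2$. If $x_0\notin U$, then $x_0\in O$.
\end{lem}

\begin{proof}
If $x_0\in U$, the infimum is attained at a point $(y_0,z_0)$ with $y_0\ne x_0$. Then $u_{\delta/2}$ decreases with slope $\delta/2$ along the segment from $x_0$ to $y_0$.

If $x_0\notin U$, put $z_0=u_{\delta/2}(x_0)$. The surface passes through $(x_0,z_0)$ and lies in $\{(y,z):z\ge z_0-\frac\delta2|y-x_0|\}$. So in a small box $D_\rho(x_0)\times(z_0-\rho,z_0+\rho)$ it is the graph of a function $g$ with $|Dg|<\delta$. Points of $\Sigma$ outside the box satisfy $z+\delta|y-x_0|\ge z_0+\delta\rho/2$. They do not affect the infimum defining $u$ near $x_0$, so $u=g$ there.
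\end{proof}

\begin{prop}\label{prop:holes}
Let $Y'\subset\Omega_0$ be compact and $d>0$. For small $\eps$ there are finitely many disjoint smooth closed disks $\Theta_j\subset\Omega_0$, of diameter less than $d$, such that $O$ contains $Y'\setminus\bigcup_j\Int\Theta_j$ and all the curves $\partial\Theta_j$.
\end{prop}

\begin{proof}
Decrease $d$ so that the closed $Rd$-neighborhood of $Y'$ lies in $\Omega_0$. Let $Y''$ be the closed $d$-neighborhood of $Y'$. Suppose that a path in $U$ joins a point $x\in Y''$ to $\partial D_{d/3}(x)$. Then Proposition \ref{prop:curve}, Lemma \ref{lem:contact} and \eqref{eq:small} give $\delta/2\le C\eps/d^2$, which is false for small $\eps$. Hence the components of $U$ which meet $Y''$ have diameter at most $2d/3$.

By Lemma \ref{lem:contact}, the compact set $Z=Y''\setminus O$ lies in $U$. Choose a smooth compact neighborhood of $Z$ in $U$, each component of which meets $Z$. The outer boundary curves of these components bound closed disks which are disjoint or nested. Let $\Theta_j$ be those maximal disks which meet $Y'$. They lie in $Y''$, their boundaries miss $Z$, and their interiors cover $Z\cap Y'$.
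\end{proof}

Taking $Y'=Y$ and $d=\delta$ proves Theorem \ref{thm:local} a).

\section{Tangent planes and curvature estimate}

\subsection{Tangencies with vertical planes}

The following argument is Rad\'o's. Counts of tangencies with more general minimal foliations are given in \cite[Section 3]{CHN}, where they yield curvature estimates without stability, and in \cite{HMW}.

\begin{lem}\label{lem:rado}
Let $G$ be a compact $F$-minimal disk whose boundary projects diffeomorphically onto $\partial D_\rho$. Suppose that its tangent planes along the boundary are not vertical. Then $G$ is the graph of a smooth function on $\overline D_\rho$.
\end{lem}

\begin{proof}
Since $\Lcal|x|^2>0$, the interior of $G$ projects into $D_\rho$. Suppose that $G$ is tangent at an interior point $p$ to a vertical plane $\{\psi=0\}$, with $\psi$ affine. By the Hartman--Wintner theorem \cite{HW}, the nonzero solution $\psi$ of $\Lcal\psi=0$ has at least four sectors of alternating signs around $p$.

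By the maximum principle, each component of $\{\psi\neq0\}$ meets $\partial G$. On $\partial G$ each sign occupies a single arc. So $\{\psi>0\}$ and $\{\psi<0\}$ are connected. Take four consecutive sectors. Join the two positive ones in $\{\psi>0\}$ and the two negative ones in $\{\psi<0\}$, and close both paths through $p$. We obtain two closed curves in a disk which cross exactly once, which is impossible.

The projection is therefore a local diffeomorphism. It is proper over $D_\rho$, hence a covering, hence a diffeomorphism.
\end{proof}

\subsection{Area and total curvature of the filled sheet}

Assume now the hypothesis of Theorem \ref{thm:local} b). Fix $r>0$ such that the closed $6r$-neighborhood of $Y$ lies in $\Omega_0$. Apply Proposition \ref{prop:holes} to the closed $5r$-neighborhood of $Y$, with $d\le\min(r/100,\delta/2)$. We work near one point of $Y$. After a translation and a dilation, this point is $0$ and $r=1$.

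Choose smooth Jordan domains $V_1,V$ whose boundaries miss all the $\Theta_j$, with
\[
\overline D_1\subset V_1\Subset D_{3/2},\qquad\overline D_4\subset V\Subset D_5.
\]
To obtain them, push circles off the holes by a diffeomorphism supported in slightly larger disjoint disks. We keep only the holes contained in $V$.

Let $P\subset\Sigma$ be the graph of $u$ over $\overline V\setminus\bigcup_j\Int\Theta_j$, and let $c_j$ be its boundary curve over $\partial\Theta_j$. By hypothesis, $c_j$ bounds a disk $G_j\subset\Sigma$. By the convex hull property, $G_j$ has diameter at most $1/50$. The connected set $P\setminus c_j$ is too large to lie in $G_j$, so $G_j\cap P=c_j$. For $i\ne j$, the disk $G_i$ misses $c_j$ and has its boundary outside $G_j$, so $G_i\cap G_j=\emptyset$. Thus
\[
S=P\cup\bigcup_jG_j
\]
is a compact disk in $\Sigma$ whose boundary lies over $\partial V$. By \eqref{eq:small} and the maximum principle,
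\begin{equation}\label{eq:height}
0<z\le C\eps^{1/3}\quad\text{on }S.
\end{equation}
We have no bound on the number of holes. Their total area is nevertheless controlled.

\begin{lem}\label{lem:area}
The area of $S$ is at most $C$.
\end{lem}

\begin{proof}
Put $u_t(x)=(1+t)u\big(x/(1+t)\big)$. Near its boundary, the dilated disk $(1+t)G_j$ is the upward oriented graph of $u_t$ over a collar in $(1+t)\Theta_j$. Since $G_j$ is $F$-minimal, the derivative at $t=0$ of $\Fcal((1+t)G_j)=(1+t)^2\Fcal(G_j)$ reduces to a boundary term:
\[
2\Fcal(G_j)=b_j:=\int_{\partial\Theta_j}\Big(f(Du)\,x\cdot n+(u-x\cdot Du)\,A(Du)\cdot n\Big),
\]
where $n$ is the outer normal of $\Theta_j$.

We now dilate the Lipschitz graph of $u$ over $\Theta_j$. Since $u$ is smooth near $\partial\Theta_j$,
\[
(1+t)^2\int_{\Theta_j}f(Du)=\int_{\Theta_j}f(Du_t)+t\int_{\partial\Theta_j}f(Du)\,x\cdot n+o(t).
\]
Convexity of $f$ and integration by parts give
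\[
\int_{\Theta_j}f(Du_t)\ge\int_{\Theta_j}f(Du)+\int_{\Theta_j}(u_t-u)\,d\mu+\int_{\partial\Theta_j}(u_t-u)\,A(Du)\cdot n.
\]
We have $|u_t-u|\le Ct$. Dividing by $t$ and letting $t\downarrow0$, we find
\[
b_j\le2\int_{\Theta_j}f(Du)+C\mu(\Theta_j).
\]
The holes are disjoint, so \eqref{eq:mass} and \eqref{eq:small} bound $\sum_j\Fcal(G_j)$. This proves the lemma, because $F$ has a positive minimum on the unit sphere and $P$ is a $\delta$-Lipschitz graph.
\end{proof}

The first estimate below is a local Gauss--Bonnet argument of the kind used in \cite{SS,Ilm}.

\begin{lem}\label{lem:curv}
On $S'=S\cap\{|x|<2\}$ we have $\int_{S'}|\II|^2\le C$ and $\int_{S'}|\nabla z|^2\le C\eps^{1/3}$.
\end{lem}

\begin{proof}
Let $\varphi=(9-|x|^2)^+$ on $S$, and let $\tau>0$ be a regular value. Each curve of $\{\varphi=\tau\}$ bounds a disk in $S$, which lies in $\{\varphi\ge\tau\}$ by the convex hull property. So the components of $\{\varphi\ge\tau\}$ are disks, and the Gauss--Bonnet formula gives
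\[
\int_{\{\varphi>\tau\}}(-K)\le\int_{\{\varphi=\tau\}}|k_g|\le\int_{\{\varphi=\tau\}}\frac{|\nabla^2\varphi|}{|\nabla\varphi|}.
\]
Multiply by $2\tau$ and integrate in $\tau$. The coarea formula and \eqref{eq:qc} yield
\[
\int_S\varphi^2|\II|^2\le C\int_S\varphi|\nabla^2\varphi|\le C\int_S\varphi\,(1+|\II|).
\]
By Young's inequality and Lemma \ref{lem:area}, $\int_S\varphi^2|\II|^2\le C$. Finally $|\Delta_Sz|\le\sqrt2\,|\II|$, so \eqref{eq:height} gives
\[
\int_S\varphi^2|\nabla z|^2=-\int_Sz\big(\varphi^2\Delta_Sz+2\varphi\,\nabla\varphi\cdot\nabla z\big)\le C\eps^{1/3}.\qedhere
\]
\end{proof}

\subsection{Curvature estimate}

\begin{proof}[\bf Proof of Theorem \ref{thm:local} b)]
By Lemma \ref{lem:curv}, the set $T=S'\cap\{|\nabla z|\ge1/2\}$ has area at most $C\eps^{1/3}$. Since $|\nabla|\nabla z||\le|\II|$, the coarea formula gives
\[
\int_{1/2}^{3/4}\mathcal H^1\big(S'\cap\{|\nabla z|=\sigma\}\big)\,d\sigma\le\int_T|\II|\le C\eps^{1/6}.
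\]
For small $\eps$, some level $\sigma\in(1/2,3/4)$ therefore has length less than $1/2$. Choose $\rho\in(3/2,2)$ such that the cylinder $|x|=\rho$ misses this level set.

Let $\beta$ be a path which starts on $\partial V_1$, avoids the holes, and is stopped when it first meets $\partial D_\rho$. Let $q\in P$ be the point over its endpoint, and let $\Gamma$ be the component of $S\cap\{|x|=\rho\}$ through $q$. At $q$ we have $|\nabla z|\le\delta<\sigma$. Hence $|\nabla z|<\sigma$ along all of $\Gamma$, and the tangent planes along $\Gamma$ are not vertical. So $\Gamma$ is a closed curve covering $\partial D_\rho$. It is embedded in the cylinder, so the covering has one sheet. By Lemma \ref{lem:rado}, the disk $G\subset S$ bounded by $\Gamma$ is the graph of a function $g$ on $\overline D_\rho$. It is upward oriented, as it is at $q$.

It remains to identify $g$ with $w$. The interior of $G$ is a component of $\Sigma\cap\{|x|<\rho\}$. The graph of $u$ over $\partial V_1\cup\beta$, with $q$ removed, is a connected subset of $\Sigma\cap\{|x|<\rho\}$ which meets $G$ near $q$. So it lies in $G$, and $g=u$ near $\partial V_1$. The directional derivatives of $g$ satisfy the maximum principle, whence $|Dg|\le\delta$ in $V_1$. Thus $\Div A(Dg)=0$ in $V_1$, and comparison gives $g\le u$ there. Since also $u\le w\le g$, the three functions agree on $V_1$.

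By \eqref{eq:small}, $\int_{D_1}w\le C\eps$. Harnack's inequality gives $w\le C\eps$ on $D_{1/2}$. By De Giorgi's theorem, the coefficients $D^2f(Dw)$ are uniformly H\"older continuous there. Schauder's estimate then gives $|Dw(0)|+|D^2w(0)|\le C\eps$.
\end{proof}

\section{Annular ends above a cone}

In this section we prove Theorem \ref{thm:cone}. Let $\eps_0$ be given by Theorem \ref{thm:local} for
\[
\Omega=\{1/2<|x|<3\},\qquad Y=\{1\le|x|\le2\},\qquad\delta=\kappa/4,
\]
and put $\delta_0=\min(\eps_0,1/2)/5$. Let $E$ be as in Theorem \ref{thm:cone}, and write $E_\rho=\rho^{-1}E$. We first show that $E$ has low points at every large scale.

\begin{lem}\label{lem:low}
For all large $\rho$, the surface $E_\rho$ contains a point with $|x|=1$ and $z\le\delta_0$.
\end{lem}

\begin{proof}
Put $\alpha=1-1/(2\Lambda^2)$ and $\psi=z-\delta_0|x|^\alpha$. We claim that $\psi$ has no interior local minimum on an $F$-minimal surface. At a point with $x=0$, it decreases along any curve with horizontal initial velocity. At a critical point with $x\ne0$, the tangent plane has an orthonormal basis $e,e'$ with $e$ horizontal and orthogonal to $x$. There
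\[
D^2\psi(e,e)=-\delta_0\alpha|x|^{\alpha-2},\qquad D^2\psi(e,e')=0,\qquad D^2\psi(e',e')\le\delta_0\alpha(1-\alpha)|x|^{\alpha-2}.
\]
So $\Lcal\psi<0$, which proves the claim.

Suppose that the lemma fails for a sequence $\rho\to\infty$. On $E_\rho\cap\{|x|\le1\}$ the function $\psi$ is proper and bounded below, so it has a minimum. It is positive where $|x|=1$, and $\partial E_\rho$ converges to the origin. By the claim,
\[
z\ge\delta_0|x|^\alpha-o(1)\quad\text{on }E_\rho\cap\{|x|\le1\}.
\]
Since $\alpha<1$, we can fix $h\in(0,\delta_0/2)$ with $(3h/\delta_0)^{1/\alpha}<\kappa h$. For large $\rho$, take a regular value $h'\in(h,2h)$ of $z$ on $E_\rho$. Let $S$ be the component of $E_\rho\cap\{z\le h'\}$ containing $\partial E_\rho$. It misses the cylinder $|x|=1$. Hence it is compact and lies in $\{|x|<\kappa h\}$. It reaches the height $h'$, because $E_\rho$ is connected and not compact. This contradicts Lemma \ref{lem:balls} for the points $(0,0)$ and $(0,h')$.
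\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:cone}]
Let $B$ be a closed ball, transverse to $E$, whose interior contains $\partial E$. By the convex hull property, $E\setminus B$ has no relatively compact component. Since $E$ has one end, $E\setminus B$ is connected. It therefore separates the simply connected manifold $\R^3\setminus B$ into two components, and $N$ points out of one of them.

It follows that, for large $\rho$,
\[
\Sigma=\big(E_\rho+(0,4\delta_0)\big)\cap\Ccal
\]
is an $F$-minimal boundary. It lies in $\{z>0\}$ by the cone hypothesis, and it meets $Y\times(0,5\delta_0]$ by Lemma \ref{lem:low}.

Consider a simple closed curve of $\Sigma$ in a ball of radius at most $\delta$ contained in $\Ccal$. The center of this ball is at distance more than $1/2$ from $(0,4\delta_0)$, while the boundary of the translated end tends to that point. If the curve were essential in the end, it would bound a compact annulus together with this boundary. For large $\rho$, Lemma \ref{lem:balls} excludes this. So the curve bounds a disk. The disk stays in the ball, hence in $\Sigma$.

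Theorem \ref{thm:local} b) now applies for all large $\rho$. Scaling back, the lowest height $w$ of $E$ is smooth on some set $\{|x|\ge\rho_0\}$, with
\[
|Dw|+|x|\,|D^2w|\le C.
\]
Its graph is a closed noncompact subsurface of $E$ with compact boundary. Since $E$ has one end, this graph contains all of $E$ outside a compact set. In particular the area growth is quadratic.

The curves of the graph over the circles $|x|=\rho$ have uniformly bounded total curvature. The Gauss--Bonnet formula and $K\le0$ give $\int_E|K|<\infty$. Finally, each partial derivative of $w$ is a bounded solution of a uniformly elliptic equation in divergence form on an exterior domain. Such a solution has a limit at infinity \cite{Mos}.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor:top}]
Rotations transform elliptic integrands into elliptic integrands, so we may take the plane to be horizontal. In the second case, extend the given graph continuously over the whole plane. Each remaining end, once a compact part is removed, lies on one side of an entire graph $z=o(|x|)$. After turning the end upside down if necessary, Theorem \ref{thm:cone} applies to it.
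\end{proof}

\section{Gradient estimate along curves}

We prove Proposition \ref{prop:curve} by treating nearly flat graphs first, then rectifiable curves, and finally arbitrary paths. Constants $C$ now depend only on $\Lambda$. Subtracting a linear function from $f$, we assume $A(0)=0$.

The class of integrands \eqref{eq:f} is invariant under rotations. If $u$ is a supersolution for $f$ and $\ell,m>0$, then
\[
x\mapsto\frac{u(x_0+\ell x)-\ell p\cdot x}{\ell m}
\]
is a supersolution for $q\mapsto m^{-2}f(p+mq)$, which satisfies \eqref{eq:f} with the same $\Lambda$. We call a supersolution in $D_R$ \emph{normalized} if $\int_{D_R}|Du|\le1$, and we put
\[
u^*(x)=\sup_{r>0}\frac1{r^2}\int_{D_r(x)\cap D_R}|Du|.
\]
This function is lower semicontinuous, and
\begin{equation}\label{eq:max}
\frac1{r^2}\int_{D_r(x)\cap D_R}|Du|\le(n+1)^2u^*(y)\quad\text{if }|x-y|\le nr.
\end{equation}

\subsection{Lipschitz graphs of small slope}

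We use coordinates $X=(s,t)$ and write $\Delta_aV=V(s+a,t)-V(s,t)$. Put $Q_r(s)=(s-r,s+r)\times(-r,r)$ and $Q_r=Q_r(0)$, and define
\[
[V]^2=\int_{|a|<1}\|\Delta_aV\|_{L^2}^2\frac{da}{a^2},\qquad
\Mcal V(s)=\sup_{0<r\le1}\Big(\frac1{r^2}\int_{Q_r(s)}|V|^2\Big)^{1/2}.
\]
In these formulas, fields on a half-plane are extended by zero. Fix a smooth function $k\ge0$ of integral one, supported in $(-1,1)$, and put $k_r=r^{-1}k(\cdot/r)$.

\begin{lem}\label{lem:trace}
If $\psi\in H^1(\{t>0\})$, then $\|\Mcal(\partial_s\psi)\|_{L^2(\R)}\le C\big([D\psi]+\|D\psi\|_{L^2}\big)$.
\end{lem}

\begin{proof}
Let $g=\psi(\cdot,0)$ and take Fourier transforms in $s$. Integrating $\partial_t|\hat\psi|^2$ gives
\begin{equation}\label{eq:trace}
|\xi|\,|\hat g(\xi)|^2\le\int_0^\infty|\widehat{D\psi}(\xi,t)|^2\,dt.
\end{equation}
For $|\xi|\ge1$ we have $\int_{|a|<1}|e^{ia\xi}-1|^2a^{-2}da\ge|\xi|/C$. Hence $\|g'\|_{L^2}\le C([D\psi]+\|D\psi\|_{L^2})$.

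Fix $s$ and $r\le1$, and put
\[
m(t)=\big(k_r*D\psi(\cdot,t)\big)(s),\qquad
b_r(s)^2=\frac1{r^3}\int_{|a|<2r}\int_{Q_r(s)}|\Delta_aD\psi|^2\,dX\,da.
\]
By Jensen's inequality, the mean of $|D\psi-m(t)|^2$ on the upper half of $Q_r(s)$ is at most $Cb_r(s)^2$. The components of $m$ satisfy
\[
m_1'(t)=\int k_r'(s-y)\big(\partial_t\psi(y,t)-m_2(t)\big)\,dy.
\]
So $|m_1(t)-k_r*g'(s)|\le Cb_r(s)$ for $0<t<r$. It suffices to consider dyadic radii, and we obtain
\[
\Mcal(\partial_s\psi)^2\le C\sup_r|k_r*g'|^2+C\sum_{i\ge0}b_{2^{-i}}^2.
\]
The integral of the first term is controlled by the Hardy--Littlewood theorem. By Fubini's theorem, the integral of the second is at most $C\int_{|a|<2}\|\Delta_aD\psi\|_{L^2}^2a^{-2}da$.
\end{proof}

\begin{lem}\label{lem:lip}
There is $\eta=\eta(\Lambda)\in(0,1)$ with the following property. For each $\tau>0$ there is $M=M(\tau,\Lambda)$ such that, for every normalized $u$ and every $\eta$-Lipschitz function $h:[0,1]\to\R$ with $h(0)=0$,
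\[
\big|\{s\in[0,1]:u^*(s,h(s))>M\}\big|\le\tau.
\]
\end{lem}

\begin{proof}
Extend $h$ to an $\eta$-Lipschitz function supported in $[0,2]$, and mollify it. By Fatou's lemma and the semicontinuity of $u^*$, it suffices to treat smooth $\eta$-Lipschitz functions supported in $(-3,3)$, with constants independent of their higher derivatives.

\medskip\noindent\textbf{1.} \emph{Flattening the graph.}
We use the regularized change of variables of \cite{Dah}. Fix a cutoff $\chi$ supported in $(-1/2,1/2)$ with $\chi(0)=1$, and set
\[
H(s,t)=\chi(t)\int k(y)\,h(s-ty)\,dy,\qquad\Psi(s,t)=(s,t+H(s,t)).
\]
Then $|DH|\le C\eta$. For small $\eta$, the map $\Psi$ is a uniformly bi-Lipschitz diffeomorphism, equal to the identity outside $Q_4$. It sends the line $t=0$ to the graph of $h$.

Put $\tilde f(X,p)=\det D\Psi\,f(p\,D\Psi^{-1})$ and $\Acal=D_p\tilde f$. Then $\Acal(X,0)=0$ and
\begin{equation}\label{eq:Acal}
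C^{-1}I\le D_p\Acal\le CI,\qquad|\Acal(X,p)-\Acal(X',p)|\le C|DH(X)-DH(X')|\,|p|.
\end{equation}
For $\tilde u=u\circ\Psi$, the distribution $\tilde\mu=-\Div\Acal(X,D\tilde u)$ is a nonnegative measure. By \eqref{eq:mass}, $\tilde\mu(Q_{10})\le C$.

The function
\[
\omega(X)=\int_{|a|<1}|\Delta_aDH(X)|^2\frac{da}{a^2}
\]
is bounded and supported in $\{|s|\le9/2,\ |t|\le1/2\}$. We claim that for every interval $I$,
\begin{equation}\label{eq:carl}
\int_{I\times(-|I|,|I|)}\omega\le C\eta^2|I|.
\end{equation}
It suffices to take $|I|\le1$. The shifts $|a|>|I|$ are controlled by $|DH|\le C\eta$. The term of $DH$ containing $\chi'$ is $C\eta$-Lipschitz in $s$, so it also satisfies the bound. The other terms have the form $\chi(t)\int k^\flat(y)h'(s-ty)\,dy$, with $k^\flat=k$ or $k^\flat=-yk$. For $|a|\le|I|$, they involve only the restriction $h_I'$ of $h'$ to the concentric interval $5I$. By Plancherel's theorem, they contribute at most
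\[
C\iint|\xi|\,|\widehat{k^\flat}(t\xi)|^2\,|\widehat{h_I'}(\xi)|^2\,dt\,d\xi\le C\|h_I'\|_{L^2}^2\le C\eta^2|I|.
\]

\medskip\noindent\textbf{2.} \emph{A comparison function with bounded mass density on the line.}
Subtract from $u$ its mean on $D_R$. The Sobolev inequality gives $\|u\|_{L^2(D_R)}\le C$. The local maximum principle \cite[Theorem 8.17]{GT} then gives $\tilde u\ge-C$ on $Q_{10}$.

For $\lambda\ge1$, let $v\in\tilde u+H_0^1(Q_{10})$ minimize the convex functional
\[
\int_{Q_{10}}\tilde f(X,Dv)+\lambda\int_{-10}^{10}(\tilde u-v)^+(s,0)\,ds.
\]
Its Euler--Lagrange equation is
\begin{equation}\label{eq:v}
-\Div\Acal(X,Dv)=\theta(s)\,ds|_{\{t=0\}},\qquad0\le\theta\le\lambda,
\end{equation}
with $\theta=\lambda$ where $v<\tilde u$ and $\theta=0$ where $v>\tilde u$. The right side is the divergence of the bounded field $(0,\theta(s)\mathbf 1_{t>0})$. In particular $v$ is continuous in $Q_{10}$.

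Testing the difference of the equations for $v$ and $\tilde u$ with $(v-\tilde u)^+$ gives $v\le\tilde u$. Testing it with $\min\{1,n(\tilde u-v)\}$ and letting $n\to\infty$ gives
\begin{equation}\label{eq:coinc}
\lambda\,\big|\{s:v(s,0)<\tilde u(s,0)\}\big|\le\tilde\mu(Q_{10})\le C.
\end{equation}
The minimum principle gives $v\ge-C$, so $\|v\|_{L^2(Q_{10})}\le C$. By Caccioppoli's inequality,
\begin{equation}\label{eq:H1}
\|v\|_{H^1(Q_9)}\le C\lambda.
\end{equation}

\medskip\noindent\textbf{3.} \emph{Half a derivative along the line.}
Put $J=\int\omega|Dv|^2$, which is finite since $\omega$ is bounded, and put $B=\Acal(X,Dv)$. Let $\zeta$ be a cutoff supported in $Q_8$ and equal to $1$ on $Q_7$. We claim that
\begin{equation}\label{eq:half}
[D(\zeta v)]^2+[\zeta B]^2\le C(\lambda^2+J).
\end{equation}
For $|a|<1$, test \eqref{eq:v} with $\Delta_{-a}(\zeta^2\Delta_av)$. By \eqref{eq:H1}, the fields $\Delta_aD(\zeta v)$ and $\zeta\Delta_aDv$ differ by at most $C\lambda|a|$ in $L^2$. Using \eqref{eq:Acal} and Young's inequality, we obtain
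\begin{equation}\label{eq:diff}
\frac1C\|\Delta_aD(\zeta v)\|_{L^2}^2\le C\lambda^2a^2+C\int|\Delta_aDH|^2|Dv|^2+\int_{\{t=0\}}\theta\,\Delta_{-a}(\zeta^2\Delta_av).
\end{equation}
Write $\zeta_\pm=\zeta(s\pm a,0)$. On the line $t=0$,
\[
\Delta_{-a}(\zeta^2\Delta_av)-\zeta\,\Delta_{-a}\Delta_a(\zeta v)
=\zeta_-(\zeta-\zeta_-)\Delta_{-a}v+\zeta(\zeta_+-\zeta)\Delta_av+\zeta(\zeta_++\zeta_--2\zeta)v.
\]
The trace of $v$ has norm at most $C\lambda$ in $H^{1/2}(-9,9)$. So the right side has $L^2$ norm at most $C\lambda|a|^{3/2}$, which is integrable against $da/a^2$.

Integrate \eqref{eq:diff} against $da/a^2$ over $\sigma<|a|<1$, and let $[\,\cdot\,]_\sigma$ be the seminorm truncated in the same way. The operator $T_\sigma=\int_{\sigma<|a|<1}\Delta_{-a}\Delta_a\,a^{-2}da$ has Fourier multiplier
\[
m_\sigma(\xi)=\int_{\sigma<|a|<1}|e^{ia\xi}-1|^2\frac{da}{a^2}\le C|\xi|.
\]
Since $m_\sigma^2\le C|\xi|\,m_\sigma$, inequality \eqref{eq:trace} gives $\|T_\sigma(\zeta v)(\cdot,0)\|_{L^2}\le C[D(\zeta v)]_\sigma$. Therefore
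\[
[D(\zeta v)]_\sigma^2\le C(\lambda^2+J)+C\lambda\,[D(\zeta v)]_\sigma.
\]
We absorb the last term and let $\sigma\to0$. This bounds the first term of \eqref{eq:half}. The bound for the second follows from \eqref{eq:H1} and $|\Delta_aB|\le C|\Delta_aDv|+C|\Delta_aDH|\,|Dv|$.

\medskip\noindent\textbf{4.} \emph{The maximal function of $Dv$.}
The field $B$ is divergence free in each half of $Q_9$. There we write $(B_2,-B_1)=Dv^\sharp$, where $v^\sharp$ has mean zero. By \eqref{eq:H1}, \eqref{eq:half} and Poincar\'e's inequality, $[D(\zeta v^\sharp)]^2\le C(\lambda^2+J)$. The inequalities $|Dv|^2\le CB\cdot Dv$ and $|B|\le C|Dv|$ give
\[
|Dv|\le C\big(|\partial_sv|+|\partial_sv^\sharp|\big).
\]
Applying Lemma \ref{lem:trace} to $\zeta v$ and $\zeta v^\sharp$ in each half-plane, we find
\[
\int_{-6}^6\Mcal(Dv)^2\le C(\lambda^2+J).
\]
Away from the graph of $h$, the function $v\circ\Psi^{-1}$ is a solution of the original equation. Its partial derivatives therefore solve linear uniformly elliptic equations in divergence form. By the local maximum principle,
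\[
|Dv(s,t)|\le C\Mcal(Dv)(s')\quad\text{if }(s,t)\in\operatorname{supp}\omega,\ t\neq0,\ |s'-s|\le|t|.
\]
Together with \eqref{eq:carl}, Carleson's inequality \cite[Chapter II, \S2]{Ste} gives $J\le C\eta^2\int_{-6}^6\Mcal(Dv)^2$. We now fix $\eta$ so small that this finite term can be absorbed. Then
\begin{equation}\label{eq:Mv}
\int_{-6}^6\Mcal(Dv)^2\le C\lambda^2.
\end{equation}

\medskip\noindent\textbf{5.} \emph{Conclusion.}
By \eqref{eq:coinc} and \eqref{eq:Mv}, all $s\in[0,1]$ outside a set of measure $C/\lambda$ satisfy
\[
v(s,0)=\tilde u(s,0),\qquad\Mcal(Dv)(s)\le\lambda^2.
\]
Fix such a point $X_0=(s,0)$ and let $r\le1$. By Poincar\'e's inequality and \cite[Theorem 8.17]{GT}, the oscillation of $v$ on $D_{r/2}(X_0)$ is at most $C\lambda^2r$. Since $\tilde u\ge v$, the supersolution $\tilde u-\tilde u(X_0)+C\lambda^2r$ is nonnegative there. Then \eqref{eq:harnack} gives
\[
\int_{D_{r/8}(X_0)}|D\tilde u|\le C\lambda^2r^2.
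\]
Large radii are controlled by the normalization. Hence $u^*(s,h(s))\le C\lambda^2$, and it remains to choose $\lambda$ with $C/\lambda\le\tau$.
\end{proof}

\subsection{Rectifiable curves}

The next lemma uses a stopping time, as in the theory of the Cauchy integral on curves \cite{Dav}.

\begin{lem}\label{lem:rect}
For each $b>0$ there is $M_b=M_b(\Lambda)$ with the following property. Let $u$ be normalized, and let $\gamma:[0,1]\to\R^2$ be $1$-Lipschitz with $\gamma(0)=0$ and $|\gamma(1)|\ge b$. Then $u^*\le M_b$ at some point of $\gamma$.
\end{lem}

\begin{proof}
There is nothing to prove for $b>1$. So it suffices to deduce the statement for $b$ from the statement for $b'=b\,(1+\eta^2/32)^{1/2}$.

Put $e=\gamma(1)$, and let $m(I)$ be the mean of $\gamma'$ on $I$. Consider the dyadic intervals having a half $I$ with $|m(I)-e|>\eta|e|/2$. Call the maximal ones \emph{stopped}. By maximality, the mean of $\gamma'$ on a stopped interval is within $\eta|e|/2$ of $e$. Let $\tilde\gamma$ be obtained by replacing $\gamma$ with its chord on each stopped interval. By Lebesgue's differentiation theorem, $|\tilde\gamma'-e|\le\eta|e|/2$ almost everywhere.

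Thus $\tilde\gamma$ describes an $\eta$-Lipschitz graph over the line $\R e$, with projected speed at least $b/2$. By Lemma \ref{lem:lip}, there is $M=M(b,\Lambda)$ such that $u^*(\tilde\gamma(s))\le M$ outside a set of parameters of measure $\eta^2b^2/64$. If the stopped intervals have total length at most $1/2$, some parameter with this bound lies outside them, and we are done.

Otherwise, let $g=m(I)$ on each half $I$ of a stopped interval, and let $g=\gamma'$ elsewhere. Then $|g|\le1$ and $\int g=e$. Moreover $|g-e|>\eta|e|/2$ on a set of measure at least $1/4$. So
\[
\int_0^1|g|^2=|e|^2+\int_0^1|g-e|^2\ge b^2\Big(1+\frac{\eta^2}{16}\Big).
\]
It follows that $|g|\ge b'$ on a set of measure at least $\eta^2b^2/32$. Choose $s$ in this set with $u^*(\tilde\gamma(s))\le M$. If $s$ is not in a stopped interval, we are again done.

In the remaining case, $s$ lies in a half $I$ of a stopped interval, with $|m(I)|\ge b'$. Let $\ell=|I|\le1/2$, and let $x_0$ be the initial point of $\gamma|_I$. All of $\gamma(I)$ is within distance $2\ell$ of $\tilde\gamma(s)$. By \eqref{eq:max}, the function $u(x_0+\ell x)/(4R^2M\ell)$ is normalized. The statement for $b'$ gives $y\in\gamma(I)$ with
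\[
\frac1{r^2}\int_{D_r(y)}|Du|\le4R^2MM_{b'}\quad\text{for }r\le\ell.
\]
For $r\ge\ell$, inequality \eqref{eq:max} gives the bound $9M$.
\end{proof}

\subsection{Arbitrary paths}

We need a standard excess decay estimate; compare \cite{DM}. Let $p_r$ be the mean of $Du$ on $D_r(x)$, and put
\[
\mathsf e(r)=\frac1{r^2}\int_{D_r(x)}|Du-p_r|.
\]
Let $v$ be the solution in $D_r(x)$ with the boundary values of $u$. Then $u-v$ solves a linear uniformly elliptic equation with right side $\mu$. Hence $\int|Du-Dv|\le Cr\mu(D_r(x))$ by \cite{LSW}. De Giorgi's theorem for the derivatives of $v$ then gives an exponent $\alpha=\alpha(\Lambda)>0$ such that
\[
\mathsf e(\vartheta r)\le C\vartheta^\alpha\,\mathsf e(r)+C\vartheta^{-2}\,\frac{\mu(D_r(x))}r\qquad(0<\vartheta<1/2).
\]
Fix $\vartheta$ with $C\vartheta^\alpha\le1/2$. Iterating, we find $C_0=C_0(\Lambda)$ such that
\begin{equation}\label{eq:decay}
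\mathsf e(\vartheta^nr)\le2^{-n}\mathsf e(r)+C_0\sigma\quad\text{if }\mu(D_s(x))\le100\,\sigma s\text{ for all }s\le r.
\end{equation}
From now on $\sigma=1/(4R^2C_0)$.

\begin{lem}\label{lem:step}
There is $M_0=M_0(\Lambda)\ge1$ with the following property. Let $u$ be normalized, let $\gamma$ be a path in $\overline D_1$ from $0$ to $\partial D_1$, and let $r_0<1/4$ be a power of $1/2$. Then there is $x\in\gamma$ for which one of the following holds:
\begin{description}
\item{a)} $r_0^{-2}\int_{D_{r_0}(x)}|Du|\le M_0$;
\item{b)} $\ell^{-2}\int_{D_{R\ell}(x)}|Du-p|\le1/2$ for some $0<\ell\le1/R$ and some $p$ with $|p|\le M_0$.
\end{description}
\end{lem}

\begin{proof}
For $x\in\gamma$, let $r(x)$ be the largest power $r$ of $1/2$ in $[r_0,1/4]$ with $\mu(D_r(x))\le\sigma r$. If there is none, put $r(x)=r_0$. Unless $r(x)=1/4$, we have $\mu(D_{2r(x)}(x))>2\sigma r(x)$.

By compactness and Vitali's lemma, there are finitely many disjoint disks $D_{2r_i}(x_i)$, with $r_i=r(x_i)$, whose triples cover $\gamma$. By \eqref{eq:mass},
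\[
\sum_ir_i\le C+\mu(D_2)/\sigma\le C.
\]
Take a chain of distinct tripled disks from one end of $\gamma$ to the other. The polygonal path through their centers joins the ends of $\gamma$, lies in their union, and has length at most $12\sum_ir_i\le C$. Cut it into a bounded number of arcs of length at most $1/2$. One of them has its ends at distance at least $1/C$. After a translation and a dilation by $2$, Lemma \ref{lem:rect} applies to this arc. We obtain an index $i$ and a point $y\in D_{6r_i}(x_i)$ with $u^*(y)\le C$. If $r_i=r_0$, then \eqref{eq:max} gives a) at $x_i$.

Otherwise $\mu(D_{r_i}(x_i))\le\sigma r_i$. Consider the points $x\in D_{r_i/2}(x_i)$ such that $\mu(D_s(x))>100\,\sigma s$ for some $s\le r_i/2$. By Vitali's lemma, they are covered by disks whose diameters have sum at most $r_i/10$. The path $\gamma$ joins $x_i$ to $\partial D_{r_i/2}(x_i)$, so some $x\in\gamma\cap D_{r_i/2}(x_i)$ is not covered.

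At this point, \eqref{eq:decay} applies with $r=r_i/2$. By \eqref{eq:max}, $r^{-2}\int_{D_r(x)}|Du|\le C$. So there is $n=n(\Lambda)$ with $\mathsf e(\vartheta^nr)\le1/(2R^2)$. This is b), with $\ell=\vartheta^nr/R$ and $p=p_{\vartheta^nr}$, since $|p|\le C\vartheta^{-2n}$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{prop:curve}]
By scaling, we may assume that $x=0$, $\ell=1$ and $u$ is normalized. Suppose that $L>2M_0$.

For small $r_0$, alternative a) of Lemma \ref{lem:step} is impossible, since $|Du|\ge L$ near $\gamma$. So b) holds for some $x_1\in\gamma$, $\ell_1$ and $p$. The function
\[
u_1(x)=\frac2{\ell_1}\big(u(x_1+\ell_1x)-\ell_1p\cdot x\big)
\]
is again a normalized supersolution. The path $\gamma$ contains a subpath in $\overline D_{\ell_1}(x_1)$ from $x_1$ to $\partial D_{\ell_1}(x_1)$. On the rescaled image of the original neighborhood of $\gamma$, we have
\[
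|Du_1|\ge2(L-M_0)\ge L.
\]
We can therefore repeat the argument. The centers stay on $\gamma$, and at each step the scale is divided by at least $R$. After finitely many steps, the whole disk $D_R$ lies in the rescaled neighborhood. Then $1\ge\int_{D_R}|Du_n|\ge\pi R^2L$, a contradiction. This proves the proposition with $C_*=2M_0$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{All} W. K. Allard, \emph{A characterization of the area integrand}, Symposia Mathematica XIV (1974), 429--444.
\bibitem{Ber} M. Bergner, \emph{A halfspace theorem for proper, negatively curved immersions}, Ann. Global Anal. Geom. 38 (2010), 191--199.
\bibitem{CM1} T. H. Colding, W. P. Minicozzi II, \emph{Complete properly embedded minimal surfaces in $\R^3$}, Duke Math. J. 107 (2001), 421--426.
\bibitem{CM2} T. H. Colding, W. P. Minicozzi II, \emph{Estimates for parametric elliptic integrands}, Int. Math. Res. Not. (2002), 291--297.
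\bibitem{CM3} T. H. Colding, W. P. Minicozzi II, \emph{The space of embedded minimal surfaces of fixed genus in a 3-manifold IV}, Ann. of Math. 160 (2004), 573--615.
\bibitem{Col} P. Collin, \emph{Topologie et courbure des surfaces minimales proprement plong\'ees de $\R^3$}, Ann. of Math. 145 (1997), 1--31.
\bibitem{CHN} P. Collin, L. Hauswirth, M. H. Nguyen, \emph{Construction of minimal annuli in $\widetilde{\rm PSL}_2(\R,\tau)$ via a variational method}, arXiv:2109.13136.
\bibitem{Dah} B. Dahlberg, \emph{Poisson semigroups and singular integrals}, Proc. Amer. Math. Soc. 97 (1986), 41--48.
\bibitem{Dav} G. David, \emph{Op\'erateurs int\'egraux singuliers sur certaines courbes du plan complexe}, Ann. Sci. \'Ecole Norm. Sup. 17 (1984), 157--189.
\bibitem{DM} F. Duzaar, G. Mingione, \emph{Gradient estimates via non-linear potentials}, Amer. J. Math. 133 (2011), 1093--1149.
\bibitem{GT} D. Gilbarg, N. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.
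\bibitem{HW} P. Hartman, A. Wintner, \emph{On the local behavior of solutions of non-parabolic partial differential equations}, Amer. J. Math. 75 (1953), 449--476.
\bibitem{Hil} S. Hildebrandt, \emph{Maximum principles for minimal surfaces and for surfaces of continuous mean curvature}, Math. Z. 128 (1972), 253--269.
\bibitem{HMW} D. Hoffman, F. Mart\'in, B. White, \emph{Morse--Rad\'o theory for minimal surfaces}, arXiv:2204.02024.
\bibitem{Ilm} T. Ilmanen, \emph{Singularities of mean curvature flow of surfaces}, preprint, 1995.
\bibitem{Jen} H. Jenkins, \emph{On two-dimensional variational problems in parametric form}, Arch. Rational Mech. Anal. 8 (1961), 181--206.
\bibitem{JS} C. Ji, K. Sheng, \emph{Openness of the stable Bernstein property for anisotropic integrands}, arXiv:2612.47809.
\bibitem{Lin} F.-H. Lin, \emph{Estimates for surfaces which are stationary for an elliptic parametric integral}, J. Partial Differential Equations 3 (1990), 78--92.
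\bibitem{LSW} W. Littman, G. Stampacchia, H. Weinberger, \emph{Regular points for elliptic equations with discontinuous coefficients}, Ann. Scuola Norm. Sup. Pisa 17 (1963), 43--77.
\bibitem{MR} W. H. Meeks III, H. Rosenberg, \emph{The geometry and conformal structure of properly embedded minimal surfaces of finite topology in $\R^3$}, Invent. Math. 114 (1993), 625--639.
\bibitem{Mos} J. Moser, \emph{On Harnack's theorem for elliptic differential equations}, Comm. Pure Appl. Math. 14 (1961), 577--591.
\bibitem{SS} R. Schoen, L. Simon, \emph{Regularity of simply connected surfaces with quasiconformal Gauss map}, Ann. of Math. Stud. 103 (1983), 127--145.
\bibitem{Ste} E. M. Stein, \emph{Harmonic analysis}, Princeton University Press, 1993.
\bibitem{Tol1} X. Tolsa, \emph{On the analytic capacity $\gamma_+$}, Indiana Univ. Math. J. 51 (2002), 317--343.
\bibitem{Tol2} X. Tolsa, \emph{Painlev\'e's problem and the semiadditivity of analytic capacity}, Acta Math. 190 (2003), 105--149.
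\bibitem{Whi} B. White, \emph{Curvature estimates and compactness theorems in 3-manifolds for surfaces that are stationary for parametric elliptic functionals}, Invent. Math. 88 (1987), 243--256.
\bibitem{Yan} Y. Yang, \emph{A halfspace theorem for global anisotropic perimeter minimizers}, arXiv:2609.03916.
\end{thebibliography}

\end{document}
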